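# The regularity problem for deterministic pushdown automata on infinite words

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regularity problem asks whether a given pushdown automaton is equivalent to a finite one. For deterministic automata on finite words it was proved decidable in 1967. In 1978 Cohen and Gold raised the question for infinite words, where it has been answered only for weak acceptance conditions.

We prove that the problem is decidable, in elementary time, for all deterministic pushdown automata with a parity or Muller condition. The proof also covers stair conditions, and hence all visibly pushdown ω-languages. It adapts a method developed for the index problem of tree automata: priorities are witnessed by nested loops, and such witnesses survive substitution.

## 1. Introduction

Pushdown automata on infinite words model non-terminating programs with recursion. They express more than finite automata, but lose many of their closure properties and algorithms. It is therefore useful to know whether the stack of a given automaton is really needed. For non-deterministic automata this is undecidable already on finite words, so one turns to deterministic ones.

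**Regularity Problem:** *Given a deterministic pushdown automaton, decide if its language is recognized by a finite automaton.*

For infinite words the problem was posed by Cohen and Gold [1978], and it is listed as open in the survey of Löding [2014]. To our knowledge, the strongest results so far are the following.

**Theorem 1.1.** *The regularity problem is decidable for deterministic pushdown automata*

1. *on finite words [Stearns 1967; Valiant 1975];*
2. *on infinite words, with a weak acceptance condition [Löding and Repke 2012].*

In both cases a language is regular exactly when it has finitely many left quotients. For the parity condition this criterion fails: a non-regular language can have just one quotient. Moreover, one cannot test whether two configurations accept the same words, because equivalence is undecidable even for deterministic Büchi one-counter automata [Böhm et al. 2017]. Can regularity nevertheless be reduced to questions about finite words?

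We show that it can. We also treat the *stair* parity condition of Löding, Madhusudan, and Serre [2004], which ignores everything that happens inside terminating procedure calls.

**Theorem 1.2.** *It is decidable in elementary time whether an ω-language is regular, when it is given by*

1. *a deterministic pushdown automaton with a parity or Muller condition;*
2. *a deterministic pushdown automaton with a stair parity condition;*
3. *a non-deterministic Büchi visibly pushdown automaton.*

*If it is regular, a finite automaton for it can be computed.*

Our starting point is the solution of the index problems for game automata by Facchini, Murlak, and Skrzypczak [2016], which extends the pattern method of Wagner [1979] and Niwiński and Walukiewicz [1998]. They reduce the priorities of an automaton until each is witnessed by nested loops, process the priorities from the greatest down, and show that substituting a part by another of the same index preserves the index. We apply this scheme to an *unknown* finite automaton equivalent to the given pushdown automaton.

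Section 3 introduces *climbs*, the pushdown counterpart of cycles, and proves substitution properties for climbs of the same type.

Section 4 contains the main argument. We move a chain of nested loops from the finite automaton to the pushdown automaton, enlarge it by substitution, and move it back. A maximal loop cannot grow in this process. Its finite paths therefore form one of finitely many deterministic context-free languages, known in advance.

In Section 5 we assemble these languages into a finite automaton of bounded size, which gives the algorithm. We do not determine the exact complexity of the problem.

Several other ideas are borrowed. Comparing language-equivalent states by the words readable inside their components comes from Abu Radi and Kupferman [2019]. The layers of Section 5.1 follow the natural colours of Ehlers and Schewe [2022]. Classifying stack segments by the ways of popping them goes back to Stearns and Valiant.

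## 2. Preliminaries

### 2.1. Words

Fix a finite alphabet $\Sigma$. For a language $K$ of finite or infinite words, its *quotient* by $u\in\Sigma^*$ is $u^{-1}K=\{z\mid uz\in K\}$. For $G\subseteq\Sigma^*$, let $\mathrm{Pref}(G)$ be the set of prefixes of words in $G$. For a prefix-closed $F\subseteq\Sigma^*$, let $[F]$ be the set of infinite words with all finite prefixes in $F$.

### 2.2. Finite automata

A *parity automaton* $\mathcal D$ is a complete deterministic finite automaton whose transitions carry natural numbers, called priorities. All its states are assumed reachable. It accepts an infinite word if the least priority seen infinitely often is even. These automata recognize exactly the regular ω-languages; see Thomas [1997] for the standard constructions.

We write $s\cdot w$ for the state reached from $s$ by reading $w$, and $L_s$ for the language accepted from $s$. Thus $L_{s\cdot w}=w^{-1}L_s$.

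A *loop* is a non-empty set $C$ of transitions forming a strongly connected graph. Its priority $\Omega(C)$ is the least priority in $C$. For a state $s$ of $C$, let $S(C,s)$ be the set of finite words whose path from $s$ uses only transitions of $C$. For $w\in S(C,s)$ we have $S(C,s\cdot w)=w^{-1}S(C,s)$.

We call $\mathcal D$ *priority-reduced* if each loop of priority $n\ge2$ is contained in a loop of priority $n-1$. The following normalization is known [Carton and Maceiras 1999; Facchini et al. 2016].

**Lemma 2.1.** *Every regular ω-language is recognized by a priority-reduced parity automaton.*

*Proof.* Suppose a loop $C$ of priority $n\geq 2$ violates the condition. Let $B$ be the greatest loop containing $C$ with $\Omega(B)\ge n-1$. Then $\Omega(B)=n$. Subtract $2$ from all priorities in $B$.

Loops inside $B$ keep the parity of their priority. Any other loop meeting $B$ has a transition of priority at most $n-2$, so it keeps its priority. Hence the language is unchanged. The sum of priorities has decreased, so the process terminates. ∎

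### 2.3. Pushdown automata

A pushdown automaton $\mathcal A$ has a finite set of states $Q$ and a finite stack alphabet $\Gamma$. A *configuration* is a word $q\gamma\in Q\Gamma^*$, with the top of the stack on the left. Its *height* is $|\gamma|$. The *head* of $qZ\beta$, where $Z\in\Gamma$, is $qZ$.

A transition rewrites a head $qZ$ into some $p\gamma$, reads a letter or the empty word $\varepsilon$, and has a priority. We assume determinism: each head has either a single $\varepsilon$-transition and no other, or no $\varepsilon$-transition and at most one transition per letter.

A *run* is a sequence of transitions applied one after another, and its *label* is the word it reads. A run from $q\gamma$ can also be executed from $q\gamma\beta$; we regard it as the same run.

An occurrence of a transition in a finite or infinite run is a *step* if no later configuration of that run is lower than its source. Every infinite run has infinitely many steps. Under the *parity condition* all transitions of a run are *counted*, and under the *stair parity condition* only the steps are. An infinite run is accepting if the least priority counted infinitely often is even. We treat both conditions together.

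Let $L(c)$ be the set of infinite words labelling an accepting run from $c$. Whether a transition is counted depends only on the rest of the run. By determinism, if a finite run with label $w$ leads from $c$ to $c'$, then

$$L(c')=w^{-1}L(c). \tag{1}$$

The initial configuration is $q_I\bot$, and $L(\mathcal A)=L(q_I\bot)$. A stack or configuration is *proper* if it ends in $\bot$. We assume that transitions preserve properness, and that every infinite word labels a run from every proper configuration. This is the usual normalization: add a bottom symbol, and redirect to a rejecting sink all missing transitions and all heads from which there is an infinite $\varepsilon$-run.

We use two known facts. The first is the quantitative form of Theorem 1.1 (1).

**Fact 1** [Valiant 1975]. *If a deterministic pushdown automaton of size $k$ accepts a regular language of finite words, then this language has a deterministic finite automaton with at most $2^{2^{\mathrm{poly}(k)}}$ states.*

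**Fact 2.** *Consider a deterministic pushdown automaton, a head $m$, and a set $Y$ of configurations given by a non-deterministic finite automaton, of total size $k$.*

1. *The configurations from which $Y$ is reachable are recognized by a non-deterministic finite automaton of size $\mathrm{poly}(k)$.*
2. *The words $w$ such that the shortest run from $m$ with label $w$ exists and ends in $Y$ are accepted by a deterministic pushdown automaton of size $2^{\mathrm{poly}(k)}$.*
3. *A context-free grammar for the labels of all runs from $m$ to $Y$ is computable in polynomial time.*

Item 1 is due to Bouajjani, Esparza, and Maler [1997]. For item 2, store on the stack the run of a deterministic automaton for the reversal of $Y$. For item 3, guess the end of the run and test membership in $Y$ while emptying the stack.

From now on we fix $\mathcal A$ and put $L=L(\mathcal A)$. A number, or the size of an automaton, is *small* if it is bounded by a fixed elementary function of the size of $\mathcal A$.

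## 3. Climbs

A regular language may be recognized by an automaton that has non-regular parts.

**Example 3.1.** For a deterministic context-free language $K$, let $L_K$ consist of the words $w_1\#w_2\#\cdots$ with $w_i\in K$ for almost all $i$. It has a single quotient. If it is regular, then so is $K=\{w\mid (w\#)^\omega\in L_K\}$, where $w$ ranges over words without $\#$.

The union $L_K\cup L_{K'}$ is recognized by a deterministic automaton that tests the blocks for one of $K,K'$ and switches to the other after each failure. It accepts if it sees infinitely many blocks and switches finitely often. If $K'$ is regular and contains $K$, the union is regular, however complicated $K$ is.

We shall list finitely many parts of $\mathcal A$ and keep the regular ones. Section 4 will show that these suffice whenever $L$ is regular.

**Definition 3.2.** A *climb* at a head $qZ$ is a finite run with non-empty label from $qZ$ to a configuration $qZ\gamma$. We say that it *pushes* $\gamma$. Its *priority* is the least priority of its counted transitions.

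The priority is well defined, since the first transition of a climb is a step. If $\pi,\pi'$ are climbs at the same head pushing $\gamma,\gamma'$, then $\pi\pi'$ is a climb pushing $\gamma'\gamma$.

In a finite or infinite concatenation of climbs, the steps are exactly the steps of the individual climbs. So the priority of $\pi\pi'$ is the minimum of the two priorities. Likewise, $\pi_1\pi_2\cdots$ is accepting exactly when the least priority shared by infinitely many $\pi_i$ is even.

The *effect* $E(\gamma)$ of $\gamma\in\Gamma^*$ is the set of triples $(p,k,p')$ such that some run leads from $p\gamma$ to the state $p'$ with empty stack, and $k$ is the least priority of all its transitions. For the empty run we take $k=\infty$. The effect of $\gamma\gamma'$ is determined by the effects of $\gamma$ and $\gamma'$. Effects thus form a monoid of exponential size, which can be computed by pushdown reachability.

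The *type* of a climb consists of its priority and the effect of the word it pushes. The type of $\pi\pi'$ is determined by the types of $\pi$ and $\pi'$.

**Definition 3.3.** For a head $m$ and a set of types $\tau$, let $G(m,\tau)$ be the set of labels of climbs at $m$ with type in $\tau$. Let $\mathcal F$ consist of all non-empty quotients of those languages $\mathrm{Pref}(G(m,\tau))$ that are regular. Put $N=|\mathcal F|$.

The members of $\mathcal F$ are prefix-closed, and $\mathcal F$ is closed under non-empty quotients. In particular, each member has a deterministic finite automaton with at most $N+1$ states.

**Lemma 3.4.** *Context-free grammars for the languages $G(m,\tau)$ are computable in elementary time, and $N$ is small.*

*Proof.* We first extend $\mathcal A$ so that its configuration shows the least counted priority of the run performed so far from $m$. For the parity condition, keep this number in the state.

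For the stair condition, annotate the stack symbols, starting with the annotation $\infty$. A transition of priority $k$ that rewrites a symbol annotated by $j$ annotates all new symbols by $\min(j,k)$. The steps of a finite run ending with a non-empty stack are exactly the transitions that rewrote an ancestor of the final top symbol. So the top annotation is the required number.

In the extended automaton, climbs with type in $\tau$ correspond to runs from $m$ to a set $Y$ of configurations recognized by a small finite automaton. Such runs have non-empty labels, because $\mathcal A$ has no infinite $\varepsilon$-runs. Fact 2 (3) gives the grammar.

A word $w$ is in $\mathrm{Pref}(G(m,\tau))$ exactly when the shortest run from $m$ reading $w$ ends in a configuration from which $Y$ is reachable. By Fact 2 (1) and (2), this language has a small deterministic pushdown automaton. If it is regular, it has a small number of quotients by Fact 1. The number of pairs $(m,\tau)$ is small too. ∎

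We now prove two substitution properties. Replacing a climb inside a longer run is problematic when the rest of the run pops only a part of what the climb has pushed. Of two consecutive copies of a climb, at least one avoids this problem.

**Lemma 3.5.** *Let $\pi,\pi'$ be climbs of the same type at a head $qZ$, and let $\xi\pi\pi\eta$ be a climb at a head $m$. Then some climb at $m$, of the same type as $\xi\pi\pi\eta$, begins with $\xi\pi'$ or with $\xi\pi\pi'$.*

*Proof.* Let $\pi,\pi'$ push $\gamma,\gamma'$, and let $\xi$ lead from $m$ to $qZ\beta$. Then $\xi\pi$ ends in $qZ\gamma\beta$. Let $h$ be the height of this configuration. There are two cases.

*The run $\eta$ never goes below height $h$.* Then the suffix $\pi\eta$ is a run from $qZ$ to some $m\alpha$, and the given climb pushes $\alpha\gamma\beta$. The run $\xi\pi'\pi\eta$ is a climb pushing $\alpha\gamma'\beta$, which has the same effect. In both climbs, the counted transitions are those of the three pieces taken separately: $\xi$, then $\pi$ or $\pi'$, then $\pi\eta$. So the priorities are equal.

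*The run $\eta$ goes below height $h$.* Write $\eta=\eta_1\eta_2$, cutting at the first such moment. Then $\eta_1$ is a run from $qZ\gamma$ to some state $p$ with empty stack. Since $E(Z\gamma)=E(Z\gamma')$, there is a run $\eta_1'$ from $qZ\gamma'$ to $p$ with empty stack and with the same least priority.

Both $\pi\eta_1$ and $\pi'\eta_1'$ lead from $qZ\gamma\beta$ to $p\gamma\beta$. Hence $\xi\pi\pi'\eta_1'\eta_2$ is a climb pushing the same word as the given one. Under the parity condition it has the same priority. Under the stair condition neither exchanged segment contains a step. Both segments have least height $h-1$, so the other steps are unaffected. ∎

**Lemma 3.6.** *Let $w,w'$ label climbs of the same type at a head $qZ$. For all proper configurations $c_1,c_2$ with this head,*

$$w^{-1}L(c_1)=w^{-1}L(c_2)\iff w'^{-1}L(c_1)=w'^{-1}L(c_2).$$

*Proof.* Let $c_i=qZ\beta_i$, and let the first climb push $\gamma$. Let $P$ be the set of states reachable with empty stack from $qZ\gamma$. By (1), the left-hand side says that $L(qZ\gamma\beta_1)=L(qZ\gamma\beta_2)$. We claim that this is equivalent to

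$$L(p\beta_1)=L(p\beta_2)\quad\text{for all }p\in P.$$

The forward implication follows from (1). For the converse, consider the runs from $qZ\gamma\beta_1$ and $qZ\gamma\beta_2$ on the same infinite word. Either they reach $p\beta_1$ and $p\beta_2$, for some $p\in P$, after reading the same prefix, or they have the same transitions and steps throughout. In both cases they agree on acceptance.

The set $P$ depends only on $qZ$ and $E(\gamma)$, so it is the same for the second climb. ∎

## 4. Maximal loops

In this section we assume that $L$ is regular, and fix a priority-reduced parity automaton $\mathcal D$ for it. We have no bound on the size of $\mathcal D$.

**Definition 4.1.** Let $C$ be a loop with $\Omega(C)\ge n$, and $s$ a state of $C$. We call $(C,s)$ *$n$-maximal* if there is no loop $C'$ with a state $s'$ such that

$$\Omega(C')\ge n,\qquad L_{s'}=L_s,\qquad S(C,s)\subsetneq S(C',s').$$

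Since $\mathcal D$ is finite, for every $(C,s)$ with $\Omega(C)\geq n$ there is an $n$-maximal $(C',s')$ with $L_{s'}=L_s$ and $S(C,s)\subseteq S(C',s')$.

**Proposition 4.2.** *If $(C,s)$ is $n$-maximal, then $S(C,s)\in\mathcal F$.*

The proof has three parts. Section 4.1 covers a loop by a language $G(m,\tau)$. Section 4.2 turns such languages back into loops, preserving nesting and acceptance. Section 4.3 applies maximality.

### 4.1. From loops to climbs

A *position* is a pair $(s,c)$ such that some run of $\mathcal A$ from the initial configuration ends in $c$, and its label leads $\mathcal D$ from the initial state to $s$. By (1), $L_s=L(c)$.

Suppose $s$ is a state of a loop $C$. A *$C$-run* from $(s,c)$ is a finite run from $c$ with label in $S(C,s)$. It leads to another position. A *$C$-climb* from $(s,c)$ is a climb at the head of $c$ whose label $w$ satisfies $w\in S(C,s)$ and $s\cdot w=s$. We call $(s,c)$ an *anchor* of $C$ if every $C$-run from it is a prefix of a $C$-climb from it.

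**Lemma 4.3.** *From every position whose state is in $C$, some $C$-run leads to an anchor of $C$.*

*Proof.* In this proof, reachability refers to $C$-runs. Call a position *low* if no position of smaller height is reachable from it. The *face* of $(s,c)$ consists of $s$ and the head of $c$.

Let $\Phi(v)$ be the set of faces of low positions reachable from $v$. This set is finite. It is non-empty, because a reachable position of least height is low. It can only shrink along $C$-runs. So we can reach a position beyond which $\Phi$ is constant, and from there a low position $v$.

The face of $v$ belongs to $\Phi(v')$ for every $v'$ reachable from $v$. Thus any $C$-run from $v$ can be prolonged to read one more letter, and then to reach a position with the face of $v$. Since $v$ is low, the resulting run never goes below its initial height. It is therefore a $C$-climb. ∎

The *language of an anchor* $(s,c)$ of $C$ is $G(m,\tau)$, where $m$ is the head of $c$ and $\tau$ is the set of types of $C$-climbs from $(s,c)$. It is non-empty. It is closed under concatenation, because $C$-climbs are, and types compose. Its words need not be readable in $C$.

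**Lemma 4.4.** *The language $G$ of an anchor $(s,c)$ of $C$ has the following properties.*

1. *Every word in $S(C,s)$ is a prefix of some $g\in G\cap S(C,s)$ with $s\cdot g=s$.*
2. *There is $g_0\in G$ such that for all $g\in G$, we have $(g_0g)^\omega\in L_s$ if and only if $\Omega(C)$ is even.*
3. *For every $g\in G$ there is $g'\in G$ with $(gg')^{-1}L_s=L_s$.*

*Proof.* Item 1 follows from the definition of an anchor, as $\mathcal A$ can read every word. Write $G=G(m,\tau)$ as above, and let $\Pi$ be the set of all climbs at $m$ with type in $\tau$.

For item 2, let $j$ be the least priority of a climb in $\Pi$. It is attained by a $C$-climb. By item 1, we can append another $C$-climb so that the resulting label $g_0$, read from $s$, uses every transition of $C$. The word $g_0^\omega$ is in $L(c)$ exactly when $j$ is even, and in $L_s$ exactly when $\Omega(C)$ is even. So $j\equiv\Omega(C)\pmod 2$. For each $g\in G$, the word $g_0g$ labels a climb of priority $j$, and the claim follows.

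For item 3, let $X$ be the set of languages $L(c')$, where $c'$ ranges over reachable configurations with head $m$. These are quotients of $L$, so $X$ is finite. A climb at $m$ with label $w$ acts on $X$ by $K\mapsto w^{-1}K$. By Lemma 3.6, the size of the image of this map depends only on the type of the climb. Hence the least size of an image over all of $\Pi$ is attained by a $C$-climb $\rho$. Let $I$ be the image of $\rho$. The label of $\rho$ leads from $s$ to $s$, so $L_s\in I$.

Let $\pi\in\Pi$ have label $g$. The climb $\pi\rho$ maps $I$ onto the image of $\rho\pi\rho$. This image is contained in $I$, and by minimality it equals $I$. So $\pi\rho$ permutes $I$, and $(\pi\rho)^k$ fixes $L_s$ for some $k\geq 1$. Take for $g'$ the label of $\rho(\pi\rho)^{k-1}$. ∎

### 4.2. From climbs to loops

Let $G\subseteq\Sigma^+$ be non-empty and closed under concatenation. A state $t$ of $\mathcal D$ is *$G$-recurrent* if for every $g\in G$ there is $g'\in G$ with $t\cdot gg'=t$. Let $C(t,G)$ be the set of transitions used when words of $G$ are read from $t$.

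**Lemma 4.5.**

1. *If $t$ is $G$-recurrent and $g\in G$, then $t\cdot g$ is $G$-recurrent and $C(t\cdot g,G)=C(t,G)$.*
2. *If $t$ is $G$-recurrent and $g\in G$, then for some $g'\in G$ the word $gg'$ labels a cycle at $t$ using exactly the transitions of $C(t,G)$. In particular, $C(t,G)$ is a loop.*
3. *There is $h\in G$ such that for every state $t$, the state $t\cdot h$ is $G$-recurrent and the path from $t$ labelled $h$ uses all transitions of $C(t\cdot h,G)$.*

*Proof.* The recurrent states form the bottom strongly connected components of the transitive graph with edges $t\to t\cdot g$, for $g\in G$. Also, $C(t\cdot g,G)\subseteq C(t,G)$ always holds. This gives item 1.

For item 2, first complete $g$ to a cycle at $t$. Then, for each transition of $C(t,G)$, append a word of $G$ that uses it and returns to $t$.

For item 3, say that $h$ *serves* $t$ if it has the required property for $t$. Every state is served by some word of $G$: move to a recurrent state and apply item 2. If $h$ serves $t$, then so does $hg$ for every $g\in G$, by item 1. If $g$ serves $t\cdot h$, then $hg$ serves $t$. So we can serve all states one after another, by appending words. ∎

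The next lemma transfers a whole chain of loops.

**Lemma 4.6.** *Let $C_0\supseteq\dots\supseteq C_k$ be loops. There are anchors $(s_i,c_i)$ of $C_i$, with languages $G_i$, and $G_i$-recurrent states $t_i$ with $L_{t_i}=L_{s_i}$, such that the loops $C_i'=C(t_i,G_i)$ satisfy*

$$C_0'\supseteq\dots\supseteq C_k'\qquad\text{and}\qquad \Omega(C_i')\equiv\Omega(C_i)\pmod 2 .$$

*Proof.* We construct the anchors and the states by induction on $i$. Once $G_i$ is fixed, $h_i$ denotes the word given for it by Lemma 4.5 (3).

Take any anchor $(s_0,c_0)$ of $C_0$. Lemma 4.4 (3) gives $g'\in G_0$ such that $t_0=s_0\cdot h_0g'$ satisfies $L_{t_0}=L_{s_0}$. This state is $G_0$-recurrent.

Let $i>0$. From $(s_{i-1},c_{i-1})$, follow a $C_{i-1}$-run to a position whose state is in $C_i$. Continue, by Lemma 4.3, to an anchor $(s_i,c_i)$ of $C_i$. Let $\xi$ be the whole run and $x$ its label.

The word $h_i\in G_i$ labels a climb $\pi'$ that has the same type as some $C_i$-climb $\pi$ from $(s_i,c_i)$. Since $C_i\subseteq C_{i-1}$, the run $\xi\pi\pi$ is a $C_{i-1}$-run from the anchor $(s_{i-1},c_{i-1})$. So it extends to a $C_{i-1}$-climb. By Lemma 3.5, a climb of the same type begins with $\xi\pi'$ or $\xi\pi\pi'$. Consequently,

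$$xyh_i\in\mathrm{Pref}(G_{i-1})\quad\text{for some }y\in G_i\cup\{\varepsilon\}.$$

The path from $t_{i-1}$ labelled $xyh_i$ therefore stays in $C_{i-1}'$. Let $t$ be its last state. By the choice of $h_i$, the state $t$ is $G_i$-recurrent and $C(t,G_i)\subseteq C'_{i-1}$. Moreover,

$$L_t=(xyh_i)^{-1}L_{s_{i-1}}=(yh_i)^{-1}L_{s_i}.$$

Lemma 4.4 (3) gives $g'\in G_i$ such that $t_i=t\cdot g'$ satisfies $L_{t_i}=L_{s_i}$. By Lemma 4.5 (1), $t_i$ is $G_i$-recurrent and $C_i'=C(t,G_i)\subseteq C_{i-1}'$.

It remains to compare the priorities. Take $g_0\in G_i$ from Lemma 4.4 (2). By Lemma 4.5 (2), there is $g\in G_i$ such that $g_0g$ labels a cycle at $t_i$ using exactly the transitions of $C_i'$. Then $\Omega(C_i')$ is even exactly when $(g_0g)^\omega\in L_{t_i}=L_{s_i}$, that is, exactly when $\Omega(C_i)$ is even. ∎

### 4.3. Maximality

*Proof of Proposition 4.2.* Let $(C,s)$ be $n$-maximal. Since $\mathcal D$ is priority-reduced, there are loops $C_0\supseteq\dots\supseteq C_k=C$ with $\Omega(C_0)\le1$ and $\Omega(C_i)=\Omega(C_0)+i$. Apply Lemma 4.6.

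We have $\Omega(C_0')\geq\Omega(C_0)$, because the two numbers have the same parity. The numbers $\Omega(C_i')$ are non-decreasing and alternate in parity, so they strictly increase. Hence $\Omega(C_k')\ge\Omega(C)\ge n$.

Write $r=s_k$, $t=t_k$, $G=G_k$, and $C'=C_k'$. Then $L_r=L_t$, and by Lemma 4.4 (1),

$$S(C,r)\subseteq\mathrm{Pref}(G)\subseteq S(C',t). \tag{2}$$

Choose $u\in S(C,r)$ with $r\cdot u=s$. By Lemma 4.4 (1), it extends to a word $uv\in G$ labelling a cycle at $r$ in $C$. Taking quotients by $u$ in (2) gives $S(C,s)\subseteq S(C',t\cdot u)$. Since $L_s=L_{t\cdot u}$ and $\Omega(C')\ge n$, maximality forces equality. Taking quotients of this equality by $v$, we get

$$S(C,r)=S(C',t\cdot uv)\supseteq\mathrm{Pref}(G).$$

The inclusion holds because $C'=C(t\cdot uv,G)$, by Lemma 4.5 (1).

Together with (2), this shows that $\mathrm{Pref}(G)=S(C,r)$. So $\mathrm{Pref}(G)$ is regular, and its quotient $S(C,s)$ belongs to $\mathcal F$. ∎

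The word $u$ above plays the role of a synchronizing word in Fischer's [1975] theory of sofic shifts. The proposition also bounds the priorities that matter in $\mathcal D$.

**Corollary 4.7.** *Every loop of $\mathcal D$ has priority at most $N$.*

*Proof.* Let $(C,s)$ be $k$-maximal, with $k\ge2$. Since $\mathcal D$ is priority-reduced, $C$ lies in a loop $C'$ of priority $k-1$. As $C'\ne C$ and $\mathcal D$ is deterministic, $S(C,s)\subsetneq S(C',s)$. So $S(C,s)\subsetneq S(C'',s'')$ for some $(k-1)$-maximal $(C'',s'')$.

A loop of priority $n\geq 1$ thus yields $k$-maximal pairs, for $k=n,\dots,1$, with strictly increasing languages. By Proposition 4.2, these are $n$ distinct members of $\mathcal F$. ∎

## 5. Regularity problem

Decidability will follow from a bound on the size of an equivalent finite automaton.

**Theorem 5.1.** *If $L$ is regular, then it is recognized by a small parity automaton.*

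Section 5.1 decomposes $L$ into layers built from the sets $[F]$, for $F\in\mathcal F$. Section 5.2 gives small automata for the layers, and Section 5.3 derives the algorithm.

### 5.1. Layers

For an ω-language $K$, let $K^{(n)}$ be $K$ if $n$ is even, and the complement of $K$ if $n$ is odd. Put $R_{N+1}(K)=\emptyset$, and for $n=N,\dots,0$ define

$$W_n(K)=K^{(n)}\cup R_{n+1}(K),$$

$$R_n(K)=R_{n+1}(K)\cup\bigcup\bigl\{\,u[F]\ \bigm|\ u\in\Sigma^*,\ F\in\mathcal F,\ u[F]\subseteq W_n(K)\,\bigr\}.$$

**Lemma 5.2.** *If $L$ is regular, then it is the union of the sets $R_n(L)\setminus R_{n+1}(L)$ over even $n\le N$.*

*Proof.* By definition, $R_n(L)\setminus R_{n+1}(L)\subseteq L^{(n)}$. So it suffices to prove that $R_0(L)=\Sigma^\omega$.

Take $\mathcal D$ as in Section 4. Let $T_n$ be the union of all sets $u[S(C,s)]$ with $\Omega(C)\ge n$ and $L_s=u^{-1}L$. Every infinite path of $\mathcal D$ eventually stays in a loop, so $T_0=\Sigma^\omega$. By Corollary 4.7, $T_{N+1}=\emptyset$. We claim that

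$$T_n\subseteq L^{(n)}\cup T_{n+1}. \tag{3}$$

Take $z\in[S(C,s)]$, with $u,C,s$ as in the definition of $T_n$. The transitions used infinitely often when $z$ is read from $s$ form a loop $C'\subseteq C$. If $\Omega(C')=n$, then $z\in L_s^{(n)}$, so $uz\in L^{(n)}$. Otherwise $\Omega(C')\geq n+1$. Write $z=wz'$ with $z'\in[S(C',s\cdot w)]$. Since $L_{s\cdot w}=(uw)^{-1}L$, we get $uz\in T_{n+1}$. This proves (3).

We now show $T_n\subseteq R_n(L)$ by downward induction, starting from $n=N+1$. In the definition of $T_n$ it is enough to use $n$-maximal pairs. By Proposition 4.2, $T_n$ is therefore a union of sets $u[F]$ with $F\in\mathcal F$. By (3) and the inductive hypothesis, each of them is contained in $W_n(L)$, and hence in $R_n(L)$. ∎

### 5.2. Upper bounds

Building an automaton for each layer from an automaton for the previous one would give a non-elementary bound. Instead, we describe all layers at once in terms of the stack of $\mathcal A$.

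A non-empty quotient of a set $u[F]$, with $F\in\mathcal F$, is again a set of this form. By downward induction on $n$, it follows that

$$w^{-1}W_n(K)=W_n(w^{-1}K)\qquad\text{and}\qquad w^{-1}R_n(K)=R_n(w^{-1}K). \tag{4}$$

Define the *profile* of an ω-language $K$ as

$$\mathrm{pr}(K)=\{(n,F)\mid 0\le n\le N,\ F\in\mathcal F,\ [F]\subseteq W_n(K)\}.$$

Unfolding the definition of $R_n$ and using (4), we obtain

$$R_n(K)=\bigcup\bigl\{\,u[F]\ \bigm|\ (k,F)\in\mathrm{pr}(u^{-1}K)\text{ for some }k\ge n\,\bigr\}. \tag{5}$$

For a proper stack $\beta$, let $\sigma(\beta)$ be the tuple of profiles $\mathrm{pr}(L(p\beta))$, for $p\in Q$. The next lemma follows the usual argument for regularity of winning regions in pushdown games [Serre 2003].

**Lemma 5.3.** *If $\sigma(\beta)=\sigma(\beta')$, then $\sigma(\gamma\beta)=\sigma(\gamma\beta')$ for all $\gamma\in\Gamma^*$.*

*Proof.* We show by downward induction on $n$ that, for all $q$ and $\gamma$, the profiles of $K=L(q\gamma\beta)$ and $K'=L(q\gamma\beta')$ contain the same pairs $(n,F)$. By symmetry, it suffices to take $(n,F)\in\mathrm{pr}(K)$ and $z\in[F]$, and prove that $z\in W_n(K')$.

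Suppose the run on $z$ from $q\gamma$ empties the stack, in a state $p$, after reading a prefix $w$. Write $z=wz'$. By (1) and (4), the pair $(n,w^{-1}F)$ belongs to $\mathrm{pr}(L(p\beta))=\mathrm{pr}(L(p\beta'))$. Hence $z'\in W_n(L(p\beta'))=w^{-1}W_n(K')$, as required.

Otherwise, the runs on $z$ from $q\gamma\beta$ and $q\gamma\beta'$ have the same transitions and steps. So $z\in K$ if and only if $z\in K'$. For each prefix $u$ of $z$ there are $q_1,\gamma_1$ with $u^{-1}K=L(q_1\gamma_1\beta)$ and $u^{-1}K'=L(q_1\gamma_1\beta')$. By the inductive hypothesis, the profiles of these two languages agree on all pairs with first coordinate greater than $n$. By (5), $z\in R_{n+1}(K)$ if and only if $z\in R_{n+1}(K')$. Since $z\in W_n(K)$, we conclude that $z\in W_n(K')$. ∎

*Proof of Theorem 5.1.* For $n\le N$ and $F\in\mathcal F$, let

$$U_{n,F}=\{u\in\Sigma^*\mid (n,F)\in\mathrm{pr}(u^{-1}L)\}.$$

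This language is regular, because $L$ has finitely many quotients.

The function $\sigma$ takes at most $2^{|Q|(N+1)N}$ values. By Lemma 5.3, it is computed by a finite automaton that reads the stack from the bottom and uses these values as states. So the set of proper configurations $c$ with $(n,F)\in\mathrm{pr}(L(c))$ has a small finite automaton. By (1) and Fact 2 (2), $U_{n,F}$ has a small deterministic pushdown automaton. By Fact 1, it has a small finite automaton.

By (5), $R_n(L)$ is the union of the languages $U_{k,F}[F]$ over $k\ge n$ and $F\in\mathcal F$. So it has a small non-deterministic Büchi automaton. By Lemma 5.2, $L$ is a Boolean combination of these $N+1$ languages. Determinize their automata, take the product, and convert the resulting Muller condition to a parity condition. Each of these three operations has elementary cost. ∎

### 5.3. The algorithm

We need one more ingredient, which is standard for the parity condition. We include a proof that also covers stairs.

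**Lemma 5.4.** *Given $\mathcal A$ and a parity automaton $\mathcal E$, one can decide in elementary time whether they recognize the same language.*

*Proof.* We claim that the languages differ exactly when, for some head $m$ and some state $e$ of $\mathcal E$, both of the following exist:

- a run from $q_I\bot$ to a configuration with head $m$, whose label $u$ leads $\mathcal E$ to $e$;
- a climb at $m$ whose label $w$ labels a cycle at $e$, such that the priority of the climb and the least priority on the cycle have different parities.

If they exist, the automata disagree on $uw^\omega$.

Conversely, suppose they disagree on some word. The run of $\mathcal A$ on it has infinitely many steps at which the head of $\mathcal A$ and the state of $\mathcal E$ are the same. Choose two of them, sufficiently late and far apart. The run between them is a climb whose priority is the least one counted infinitely often. The least priority on the corresponding cycle is the least one seen infinitely often by $\mathcal E$. This proves the claim.

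By Fact 2 (3) and Lemma 3.4, both conditions reduce to non-emptiness tests for intersections of context-free and regular languages. ∎

*Proof of Theorem 1.2.* Given $\mathcal A$ with a parity or stair parity condition, enumerate all parity automata up to the size bound of Theorem 5.1. Compare each with $\mathcal A$ using Lemma 5.4. If one is equivalent, return it. If none is, $L(\mathcal A)$ is not regular.

A Muller condition is turned into a parity condition by keeping a latest appearance record in the state [Thomas 1997]. This completes items 1 and 2.

Visibly pushdown automata [Alur and Madhusudan 2004] are pushdown automata in which the input letter dictates whether to push, pop, or leave the stack unchanged. Löding, Madhusudan, and Serre [2004] construct, for each non-deterministic Büchi visibly pushdown automaton, an equivalent deterministic one of exponential size with a stair parity condition. So item 3 follows from item 2. ∎
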